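# Irreversibility stabilizes phase coexistence in the planar kinetic Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider attractive nearest-neighbour spin-flip dynamics on $\mathbb Z^2$ that preserve the zero-field Ising measure, at any $\beta>\beta_c$. We prove that phase coexistence is stable under small perturbations of the rates if and only if the dynamics is not reversible. The perturbation may break spin-flip symmetry, translation invariance and attractivity. Both phases survive it, and each is approached exponentially fast. In particular, after an arbitrarily small non-reversible term is added, Glauber dynamics has two phases in a whole interval of magnetic fields. The proof rests on an exact computation of interface speeds, valid up to the critical point.

## 1. Introduction

Crawford and De Roeck [CR] asked whether the phase diagram of Ising Glauber dynamics survives a small non-reversible change of the rates. They proved that uniqueness of the stationary measure does, away from the critical point, and they left the coexistence region open. The obstacle they identified is that minority droplets shrink slowly, by curvature, whereas proofs of stability need droplets to be eroded at a positive speed.

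We show that in the plane, among natural dynamics for the Ising model, slow erosion is peculiar to the reversible ones.

**Theorem 1.1 (Stability of coexistence).** *Let $\beta>\beta_c$. Consider a translation-invariant, spin-flip symmetric, attractive nearest-neighbour dynamics on $\mathbb Z^2$, with positive rates, that preserves the Ising measure. All its sufficiently small perturbations of a given finite range have at least two stationary measures if and only if it is not reversible.*

The precise statement is Theorem 2.2. It covers dynamics arbitrarily close to Glauber dynamics. The equilibrium phase diagram is therefore unstable along the whole coexistence line, which an arbitrarily weak irreversibility opens into a region (Corollary 2.3). The range of temperatures is optimal: for $\beta\le\beta_c$ these dynamics are ergodic, by attractivity and [K].

The mechanism is explicit. Put $S=\sinh2\beta$, so that $\beta>\beta_c$ means $S>1$. Irreversibility makes flat interfaces drift. We compute the drift coefficient to be $2S$ for interfaces along an axis and $1+S^2$ for diagonal ones. If these were equal, a triangular droplet would merely be translated. Instead its sides close in at a speed proportional to $(S-1)^2$.

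We do not treat $d\ge3$. Nor do we decide whether reversible dynamics keeps two phases under all *symmetric* perturbations.

### 1.1 Previous results

Stable coexistence goes back to Toom's theorem on noisy eroders [T], whose physical meaning was explained by Bennett and Grinstein [BG]. Continuous-time versions are due to Gray [Gr], building on [BrG], and recently to Chakraborty and Lee [CL]. These results concern weak noise around a dynamics for which a constant configuration is absorbing. Our coarse-grained rule is of the type used there, but the phases we perturb may be arbitrarily close to criticality.

Künsch [K] found non-reversible rates that preserve the planar Ising measure, and Godrèche and Bray [GB] classified the nearest-neighbour ones. Godrèche and Pleimling [GP] predicted stable coexistence for such models. Godrèche and Luck [GL] studied the totally asymmetric case by simulations and a zero-temperature analysis. Theorem 1.1 proves this prediction. To our knowledge, the interface speeds at positive temperature were not known.

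For reversible dynamics, see [GS, GG] for recent progress on phase ordering and droplet lifetimes. We need only the earlier mixing bound of [LMST].

## 2. A stability theorem for non-reversible Ising dynamics

### 2.1 Setup and result

Fix $\beta>\beta_c$. Let $\mathcal H(\sigma)=-\sum_{x\sim y}\sigma_x\sigma_y$, with pure phases $\mu^\pm$ and magnetization $m^*>0$. We write $|\cdot|$ for the sup norm, $B_x(r)$ for its balls, and $\|u\|$ for the Euclidean norm. Constants $C$ may change from line to line.

Let $c_x(\sigma)$ be the rate of the flip $\sigma\to\sigma^x$. The time-reversed rates are
$$c^*_x(\sigma)=c_x(\sigma^x)\exp\Big(-2\beta\sigma_x\sum_{y\sim x}\sigma_y\Big).$$
We call $c$ *admissible* if the following hold.

1. $c_x$ is a strictly positive function, the same for all $x$, of the four products $\sigma_x\sigma_{x\pm e_i}$.
2. (Attractivity.) $c_x$ is increasing on $\{\sigma_x=-1\}$ and decreasing on $\{\sigma_x=1\}$.
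3. On every large torus the Ising measure is stationary, that is, $\sum_x(c_x-c_x^*)=0$.

Reversibility means $c=c^*$. Künsch's rates are
$$k_x^{NE}=\exp\big(-2\beta\sigma_x(\sigma_{x+e_1}+\sigma_{x+e_2})\big)$$
and the analogous $k^{NW},k^{SW},k^{SE}$. We have $(k^{NE})^*=k^{SW}$, and expanding the exponentials gives
$$j_x:=k^{NE}_x-k_x^{SW}=\sum_{i=1}^3g_i\,(b^i_x-b^i_{x-d_i}),\tag{2.1}$$
where
$$b^1_x=\sigma_x\sigma_{x+e_1},\qquad b^2_x=\sigma_x\sigma_{x+e_2},\qquad b^3_x=\sigma_{x+e_1}\sigma_{x+e_2},$$
$$(d_1,d_2,d_3)=(e_1,e_2,e_1+e_2),\qquad g_1=g_2=-S\cosh2\beta,\qquad g_3=S^2 .$$
So these rates are admissible. They account for all possible irreversibility, as is implicit in [GB].

**Lemma 2.1.** *For admissible $c$ there are $\alpha,\gamma\in\mathbb R$ with*
$$c-c^*=\alpha(k^{NE}-k^{SW})+\gamma(k^{NW}-k^{SE}).$$

*Proof.* Expand $c-c^*$ in monomials of the four products $\eta_N,\eta_E,\eta_S,\eta_W$. By condition 3, only differences of translates can occur. These are $\eta_N-\eta_S$, $\eta_E-\eta_W$, $\eta_N\eta_E-\eta_S\eta_W$ and $\eta_N\eta_W-\eta_S\eta_E$. Choose $\alpha,\gamma$ to remove the last two. The remainder $f$ is linear in $\eta$ and satisfies $f^*=-f$, that is, $f e^{-2\beta\sum\eta}=f$. It thus vanishes whenever $\sum\eta\ne0$, which forces $f=0$. ∎

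**Theorem 2.2.** *Let $c$ be admissible and not reversible. For all $r<\infty$ and $\epsilon>0$ there are $\delta>0$ and $C$ with the following property. If $c'$ are any rates of range $r$ with $\sup_{x,\sigma}|c'_x(\sigma)-c_x(\sigma)|\le\delta$, then the $c'$-dynamics has stationary measures $\nu^+,\nu^-$ such that:*

*(a) $\nu^\pm$ can be coupled with $\mu^\pm$ so that each spin disagrees with probability at most $\epsilon$;*

*(b) started from all $\pm$, for every local function $f$,*
$$|\mathbb E f(\sigma_t)-\nu^\pm(f)|\le C\,|\mathrm{supp}f|\,\|f\|_\infty\,e^{-t/C}.$$

For $\epsilon<m^*/2$ the two measures differ. Conversely, if $c$ is reversible, then $c_xe^{-h\sigma_x}$ is attractive and reversible for the Ising model in a field. It has a unique stationary measure for every $h\neq0$ [Li, Chapter IV]. So Theorem 2.2 implies Theorem 1.1.

#### 2.1.1 Main application: Glauber dynamics

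Let $c^{\beta,h}_x=\exp(-\beta\sigma_x(h+\sum_{y\sim x}\sigma_y))$. The rates $c^{\beta,0}+\varepsilon k^{NE}$ are admissible, with $\alpha=\varepsilon$.

**Corollary 2.3.** *For all $\beta>\beta_c$ and $\varepsilon>0$ there is $h_0>0$ such that the rates $c^{\beta',h}+\varepsilon k^{NE}$ have two phases, each approached exponentially fast, whenever $|h|+|\beta'-\beta|\le h_0$. The parameters $h$ and $\beta'$ may depend on the site.*

### 2.2 Coupling construction and fronts

Let $\lambda=2+2\sup c$ and $\delta\le1$. Each site carries a rate-$\lambda$ Poisson process of arrivals, with independent uniform marks $U\in[0,1]$. At an arrival at $x$, the spin becomes $+1$ if $U\le\pi_x(\sigma)$ and $-1$ otherwise. Here $\pi_x=c_x/\lambda$ if $\sigma_x=-1$, and $\pi_x=1-c_x/\lambda$ if $\sigma_x=1$.

Since $\pi_x$ is increasing, the resulting random flow $\Phi_{s,t}$ is monotone. The same arrivals define a flow $\Phi'_{s,t}$ for $c'$. Call an arrival *perturbed* if $U$ is within $\delta/\lambda$ of one of the at most 32 values of $\pi_x$. Perturbed arrivals have rate at most $64\delta$, and at all other arrivals the two update rules coincide.

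A *light ray* is a path running backwards in time that may jump to a neighbouring site at each arrival it meets. By the usual path count, there is $V\ge1$ such that, with probability at least $1-Ce^{-t}$, no light ray from a given point travels farther than $Vt$ within time $t$.

Theorem 2.2 rests on two facts about the unperturbed dynamics, proved in Sections 3 and 4. Both hold for every admissible $c$.

**Lemma 2.4 (Relaxation inside a phase).** *The measure $\mu^+$ is stationary. For $\xi\sim\mu^+$, the quantity*
$$e(t)=\mathbb P\big(\Phi_{0,t}(+)_0\ne\Phi_{0,t}(\xi)_0\big)$$
*decays faster than any power of $t$.*

For $u\in\{-1,0,1\}^2\setminus\{0\}$ define
$$v(u)=\big(\alpha(u_1+u_2)+\gamma(u_2-u_1)\big)\times\begin{cases}2S,&\|u\|^2=1,\\1+S^2,&\|u\|^2=2.\end{cases}$$

**Theorem 2.5 (Exact front speeds).** *Let $\xi$ be independent of the arrivals after time $0$, with law dominating $\mu^+$. Let $\xi^u$ equal $\xi$ on $\{u\cdot x\ge0\}$ and $-1$ elsewhere. For all $\epsilon>0$ and $K<\infty$, with probability tending to one as $t\to\infty$, uniformly in the law of $\xi$,*
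$$\Phi_{0,t}(\xi^u)_x=\Phi_{0,t}(+)_x\qquad\text{for all }|x|\le Kt\text{ with }u\cdot x\ge(\epsilon-v(u))t .$$

Since $v$ is odd, spin-flip symmetry shows that the minus phase occupies the other side of the line $u\cdot x=-v(u)t$. The speed is thus exact.

If $c$ is not reversible, there are $u^1,u^2,u^3$ with
$$u^1+u^2+u^3=0,\qquad v(u^1)+v(u^2)+v(u^3)>0.\tag{2.2}$$
If $\alpha\ne0$, take $(1,1),-e_1,-e_2$, multiplied by the sign of $\alpha$; the sum of the speeds is $2|\alpha|(S-1)^2$. Otherwise take $(-1,1),e_1,-e_2$, multiplied by the sign of $\gamma$, which gives $2|\gamma|(S-1)^2$.

### 2.3 Coarse graining: proof of Theorem 2.2

Write $v_i=v(u^i)$. Fix an integer $N$ with $N\sum v_i>18$. Then fix an integer $M\ge2NV+1$ so large that the sets
$$A_i=\{y\in\mathbb Z^2:|y|\le M,\ u^i\cdot y\ge Nv_i-6\}$$
are nonempty. Consider the monotone cellular automaton
$$\phi(X)_z=\max_i\min_{y\in A_i}X_{z+y},\qquad X\in\{0,1\}^{\mathbb Z^2}.$$
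If the zeros of $X$ lie in $\bigcap_i\{u^i\cdot z<a_i\}$, then those of $\phi(X)$ lie in the same set with $a_i$ replaced by $a_i-Nv_i+6$. By (2.2), this set is empty after finitely many steps. So $\phi$ is an eroder: it removes every finite set of zeros.

Let $L\ge r$ be a large integer, and put
$$T=NL,\qquad Q_z=Lz+[0,L)^2,\qquad \xi^k=\Phi_{(k-1)T,kT}(+).$$
The law of $\xi^k$ dominates $\mu^+$. Call $(z,k)$ *good* if the following hold.

1. There is no perturbed arrival in $B_{Lz}(3ML)\times[(k-1)T,(k+1)T]$.
2. During this time interval, no light ray starting in $B_{Lz}(2ML)$ travels farther than $(M-1)L$.
3. For each $i$, take the configuration equal to $\xi^k$ on $H_i=\{u^i\cdot(x-Lz)\ge v_iT-4L\}$ and to $-1$ elsewhere. Its image under $\Phi_{kT,(k+1)T}$ agrees with $\xi^{k+1}$ on $Q_z$.

Goodness depends only on the arrivals in the region in item 1. By Theorem 2.5, its probability tends to one if we let $L\to\infty$ and then $\delta\to0$.

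Let $\sigma_t$ be the $c'$-process started from all $+$ at any time $t_0$, and set $\sigma_t=+$ before $t_0$. Say that $z$ is *plus at step $k$* if $\sigma_{kT}\ge\xi^k$ on $Q_z$. We claim:

> If $(z,k)$ is good and, for some $i$, all of $z+A_i$ is plus at step $k$, then $z$ is plus at step $k+1$.

If $t_0>kT$, this follows from items 1 and 2 and monotonicity. Otherwise these items show that, on $Q_z$, we have $\sigma_{(k+1)T}=\Phi_{kT,(k+1)T}(\sigma_{kT})$, and that only the cells $Q_{z+y}$ with $|y|\le M$ matter. Those that meet $H_i$ have $y\in A_i$. So item 3 and monotonicity give the claim.

By [LSS], the points that are not good can be covered by an i.i.d. set of arbitrarily small density $p$. Let $X(z,k)$ be the maximal stationary trajectory of $\phi$ in which $X(z,k+1)$ is set to zero whenever $(z,k)$ lies in this set. By the claim, $X(z,k)=1$ implies that $z$ is plus at step $k$, whatever $t_0$ is.

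We use two theorems on monotone eroders.

- $\mathbb P(X(0,0)=0)\to0$ as $p\to0$ [T].
- For each fixed $\ell$ and small $p$, the diameter of the $\ell$-connected space-time cluster of zeros at the origin has an exponential tail [HT, Corollary 9.5].

Call $(z,k)$ *clean* if it is good and $X(z+y,k)=1$ for all $|y|\le M$. A point that is not clean is within distance $M$ of a zero of $X$.

Suppose that $(z,k)$ is clean and $t_0\le(k-1)T$. On the cells $Q_{z+y}$ with $|y|\le M$, items 1 and 2 give $\sigma_{kT}\le\xi^k$, and hence equality. Therefore
$$\sigma_t=\Phi_{(k-1)T,t}(+)\quad\text{on }Q_z,\qquad kT\le t\le(k+1)T.\tag{2.3}$$

Now take two starting times $t_0,t_0'\le0$. A disagreement between the two processes at $(x,t)$ can be traced back to time $T$ along a path of disagreements with jumps of size at most $r$. By (2.3), this path visits no clean box. So there is a $(2M+1)$-connected cluster of zeros, of diameter at least $t/T-C$, within distance $M$ of the box containing $(x,t)$. This has probability at most $Ce^{-t/C}$.

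Hence the law of $\Phi'_{0,t}(+)$ converges to a measure $\nu^+$ satisfying (b). It is stationary by the Feller property. By (2.3) at $t=kT\to\infty$, (a) holds with error at most $\mathbb P(\text{not clean})+e(T)$, which is as small as we wish. The minus phase is symmetric. ∎

## 3. Relaxation inside a phase

We prove Lemma 2.4 by transferring a mixing estimate from reversible dynamics, through relative entropy.

The Ising measures $\mu_N$ on the tori $(\mathbb Z/N\mathbb Z)^2$ converge to $\frac12(\mu^++\mu^-)$ [A], so this mixture is stationary. The evolution preserves ergodicity under translations, so it maps $\mu^+$ to $\mu^+$ or $\mu^-$. By continuity in time, it fixes $\mu^+$.

### 3.1 Input from reversible dynamics

For all $\beta>\beta_c$, the Gibbs measure in a box with plus boundary condition satisfies [CCS]
$$\mu^+_{B_0(L)}(\sigma_0)-m^*\le Ce^{-L/C}.\tag{3.1}$$
Heat-bath dynamics in this box has mixing time at most $L^{C\log L}$ [LMST].

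Realize the heat-bath dynamics monotonically, from marked arrivals $\omega$ with law $P$. For $s\ge1$, run it in $B_x(Vs)$ twice: from $\sigma$ with minus boundary condition, and from all $+$ with plus boundary condition. Let $E_x(\sigma)$ be the event that the two spins at $x$ differ at time $s$. It is decreasing in $\sigma$.

Its probability $\varepsilon(s)$ for $\sigma\sim\mu^+$ decays faster than any power. Indeed, up to a light-ray error, it is half the excess magnetization at time $s$ of the infinite-volume heat-bath dynamics started from all $+$. That excess is bounded by comparison with the plus box of radius $L=\log^2s$, using the two facts above.

### 3.2 Proof of Lemma 2.4

Let $\nu=f\mu_N$ be the law at time $t$ of the $c$-dynamics on the torus, started from all $+$. Put
$$h(t)=N^{-2}H(\nu|\mu_N),\qquad D(t)=N^{-2}\mathcal E(\sqrt f,\sqrt f),$$
where $H$ is relative entropy and $\mathcal E$ is the heat-bath Dirichlet form. Since $\mu_N$ is stationary and the rates are positive, $h'\le-D/C$. Also $h(0)\le C$. We claim that, for every $s\ge1$,
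$$h\le Cs^4D+Cs\,\varepsilon(s)+e^{-s}+o(1).\tag{3.2}$$
Here $o(1)$ refers to $N\to\infty$, uniformly for bounded $t$.

Let $\sigma\sim\nu$. Let $\xi$ be an independent sample of $\mu^+$ on an $N\times N$ box, placed on the torus; its law has entropy at most $CN$ relative to $\mu_N$. Evolve both by heat-bath dynamics for time $s$, with the same $\omega$.

We apply the Donsker–Varadhan change of measure. When the process started from $\sigma$ is in state $\sigma'$, multiply the intensity of the arrivals that would flip its spin at $x$ by $\sqrt{f(\sigma'^x)/f(\sigma')}$. Under the new law $Q$, this process is reversible for $\nu$, so $\sigma_s\sim\nu$. By Girsanov's formula, the change costs relative entropy $sN^2D$. As $\xi$ remains independent of $\omega$, contraction of relative entropy gives
$$H(\mathrm{law}_Q\,\xi_s\,|\,\mu_N)\le sN^2D+CN.\tag{3.3}$$

Let $\rho$ be the expected fraction, under $Q$, of sites where $\sigma_s\ne\xi_s$. A disagreement at $x$ implies $E_x(\sigma)\cup E_x(\xi)$. The local limit of $\nu$ dominates $\mu^+$. So before the change of measure these events have average probability at most $2\varepsilon(s)+o(1)$.

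Given $(\sigma,\xi)$, the events split into $Cs^2$ families, each independent under $P$. Apply the entropy inequality to their number divided by $Cs^2$, and use Hölder's inequality over the families. This gives
$$\rho\le Cs^3D+C\varepsilon(s)+o(1).\tag{3.4}$$

The mean energies of $\sigma_s$ and $\xi_s$ differ by at most $C\rho N^2$. Their Shannon entropies differ by at most the entropy of the disagreement set, which is at most
$$N^2\rho\log(e/\rho)\le N^2(s\rho+e^{-s}).$$
Together with (3.3) and (3.4), this proves (3.2).

Gronwall's inequality now gives
$$h(t)\le Ce^{-t/(Cs^4)}+Cs\varepsilon(s)+e^{-s}+o(1).$$
With $s=t^{1/5}$, we see that $\bar h(t)=\limsup_Nh(t)$ decays faster than any power.

Finally, pack the torus with at least $N^2/(Ct^2)$ non-adjacent boxes of radius $t$. Given the spins outside them, the boxes are independent under $\mu_N$. So one of them has mean conditional relative entropy at most $Ct^2h$. Pinsker's inequality, (3.1) and translation invariance give
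$$\nu(\sigma_0)\le m^*+Ce^{-t/C}+Ct\sqrt h.$$
Letting $N\to\infty$, we obtain $2e(t)\le Ce^{-t/C}+Ct\,\bar h(t)^{1/2}$. ∎

## 4. The speed of a front

### 4.1 The twisted torus

We study a stationary process with one interface. Fix $u$, let $u^\perp$ be its rotation by a right angle, and put
$$w=2u^\perp/\|u\|^2,\qquad m=\lceil n\log^5n\rceil,\qquad\mathbb T=\mathbb Z^2/(\mathbb Z\,nu+\mathbb Z\,mw).$$
This torus has $2nm$ sites. Let $\mu$ be the Ising measure on configurations with $\sigma_{x+nu}=-\sigma_x$ and $\sigma_{x+mw}=\sigma_x$. By Lemma 2.1 and (2.1), $\mu$ is stationary for the rates $c$. Write $\mathcal L,\mathcal L^*$ for the generators with rates $c,c^*$.

Put $\kappa_0=\pi/(n\|u\|^2)$ and $\chi_x=e^{-\mathrm i\kappa_0u\cdot x}$. Define
$$F=\sum_{x\in\mathbb T}\chi_x\sigma_x,\qquad G=\tfrac12(\mathcal L-\mathcal L^*)F=-\sum_{x\in\mathbb T}\chi_x\sigma_x(c_x-c_x^*).$$
Define the height $a(\sigma)$, modulo $2\pi/\kappa_0$, by $\mathrm iF=|F|e^{-\mathrm i\kappa_0a}$.

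Circuits are taken in the triangular lattice obtained by adding one family of diagonals to $\mathbb Z^2$. Let $A^\pm_x(r)$ be the event that $B_x(2r)\setminus B_x(r)$ contains a circuit of $\pm$ spins around $x$.

The next two lemmas say that $a$ locates the interface and that it moves at constant speed.

**Lemma 4.1.** *For each $\epsilon>0$, the following holds with $\mu$-probability tending to one. We have $|F|\ge m^*nm$, and $A_x^\pm(n^{3/4})$ occurs for all $x$ with $\pm\sin(\kappa_0(u\cdot x-a))\ge\epsilon$.*

**Lemma 4.2.** $\|G-\mathrm i\kappa_0v(u)F\|_{L^2(\mu)}=o(m)$.

By linearity and the reflection $x_1\to-x_1$, it suffices to prove Lemma 4.2 when $c-c^*=j$. We assume this in Sections 4.2–4.4.

### 4.2 A conserved current and its spectrum

Let $p(x)=u^\perp\cdot x$. The torus consists of $2m$ *rings* $\{p=l\}$ of $n$ sites each. Let $\mathsf T$ be the transfer matrix from ring $0$ to ring $2$, identified by translation by $w$, with the energy inside these two rings counted with weight one half. Reflection in ring $1$ shows that $\mathsf T$ is symmetric and positive semidefinite. It commutes with the shift $(\Theta\psi)(\sigma)=\psi(\sigma_{\cdot+u})$.

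By (2.1),
$$\sum_{p(x)=l}j_x=J_l-J_{l-1},\qquad J_l=\sum_{i,x}g_i\big(\mathbf 1_{p(x)\le l}-\mathbf 1_{p(x+d_i)\le l}\big)b^i_x ,\tag{4.1}$$
where $x$ is taken modulo $nu$. The function $J_l$ depends only on rings $l$ and $l+1$. Since $j^*=-j$,
$$\sum_{\sigma_y=\pm1}e^{-\beta\mathcal H(\sigma)}j_y(\sigma)=0.\tag{4.2}$$
Applied on ring $1$, these identities show that inserting $J_0$ or $J_1$ into the sum defining $\mathsf T$ gives the same matrix $\mathsf J$. Applied on ring $0$, they give $\mathsf{JT}=\mathsf{TJ}$. Clearly $\mathsf J$ commutes with $\Theta$.

To find the eigenvalues of $\mathsf J$, multiply the Boltzmann weight by $\exp(\vartheta\sum_lJ_l)$. This gives an Ising model on a triangular lattice, in which the bonds $b^i$ have couplings
$$(K_1,K_2,K_3)=(\beta,\beta,0)+\vartheta\,(g_ip(d_i))_{i=1,2,3}.$$
Its characteristic polynomial is
$$P(\theta)=\prod_i\cosh2K_i+\prod_i\sinh2K_i-\sinh2K_1\cos\theta_1-\sinh2K_2\cos\theta_2-\sinh2K_3\cos(\theta_1-\theta_2).$$
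It is positive for small $\vartheta$.

We use the Kac–Ward formula on the torus ([Ci], [CD, Section 2]), applied to the dual hexagonal lattice. In the low-temperature regime, the partition function with an antiperiod $f_1$ and a period $f_2$ is
$$\frac12\sum_{U,U'=\pm1}(-U')\prod_{\theta:\ e^{\mathrm i\theta\cdot f_1}=U,\ e^{\mathrm i\theta\cdot f_2}=U'}2P(\theta)^{1/2},\tag{4.3}$$
where $\theta\in(\mathbb R/2\pi\mathbb Z)^2$. The other three choices of periods and antiperiods give the same sum with other signs.

Write $\theta=\kappa u+\varphi u^\perp$, with $|\kappa|\le\pi/\|u\|^2$. Then $P$ has degree at most one in $\varphi$, because $K_3=0$ when $u^\perp=\pm(1,-1)$. Hence
$$P=\varrho(\kappa)\,|1-\zeta(\kappa)e^{-\mathrm i\varphi}|^2,\qquad|\zeta|<1,\qquad\zeta(-\kappa)=\overline{\zeta(\kappa)},$$
with $\varrho,\zeta$ real-analytic in $(\kappa,\vartheta)$ and $\varrho,\zeta^2$ periodic in $\kappa$. At $\vartheta=0$,
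$$P=\begin{cases}1+S^2-S\cos\kappa-S\cos\varphi,&\|u\|^2=1,\\1+S^2-2S\cos\kappa\cos\varphi,&\|u\|^2=2.\end{cases}$$
So at $\vartheta=0$, $\zeta$ is real and even, and $|\zeta|$ has a strict maximum $\zeta(0)=:e^{-\tau_0}$.

Take $f_1=nu$ and $f_2=mw+ku$ in (4.3), and carry out the product over $\varphi$. The partition function becomes
$$\sum_{U=\pm1}\Lambda_U^m\sum_{\substack{I\subset\mathcal K_U\\|I|\text{ odd}}}\ \prod_{\kappa\in I}\zeta(\kappa)^{2m}e^{\mathrm ik\kappa\|u\|^2}.\tag{4.4}$$
Here $\mathcal K_U$ consists of the $n$ solutions of $e^{\mathrm in\kappa\|u\|^2}=U$, and $\Lambda_U=\prod_{\mathcal K_U}4\varrho(\kappa)$. Riemann sums of analytic periodic functions converge exponentially fast. So $\log(\Lambda_+/\Lambda_-)$ and its $\vartheta$-derivative are $O(e^{-n/C})$.

At $\vartheta=0$, expression (4.4) equals $\mathrm{Tr}(\mathsf T^m\Theta^k)$, and its derivative equals $2m\,\mathrm{Tr}(\mathsf T^{m-1}\mathsf J\Theta^k)$. This holds for all $k$ and all large $m$, so we can read off the joint spectrum.

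Fix a small $\epsilon>0$. For $\kappa\in\kappa_0\mathbb Z$ with $|\kappa|\le\epsilon$, the term $I=\{\kappa\}$ gives a simple joint eigenvalue of $(\mathsf T,\Theta)$. Indeed, other singletons have other eigenvalues of $\Theta$, and larger sets have smaller eigenvalues of $\mathsf T$. The corresponding unit eigenvector satisfies
$$\Theta\psi_\kappa=e^{\mathrm i\kappa\|u\|^2}\psi_\kappa,\qquad\mathsf T\psi_\kappa=t_\kappa\psi_\kappa,\qquad\mathsf J\psi_\kappa=t_\kappa\big(z_n+\mathrm i\omega(\kappa)+O(e^{-n/C})\big)\psi_\kappa.\tag{4.5}$$
Here $t_\kappa=\Lambda_U\zeta(\kappa)^2$, the number $z_n$ does not depend on $\kappa$, and $\mathrm i\omega=\partial_\vartheta\log\zeta$. If $\Pi$ projects onto the span of these vectors, (4.4) also gives, for large $n$,
$$\mathrm{Tr}\big((1-\Pi)\mathsf T^l\big)\le n^{-10}\|\mathsf T\|^l\qquad(l\ge\log^2n-2).\tag{4.6}$$

It remains to compute $\omega$. Let $q(\theta)=2S(\sin\theta_1+\sin\theta_2)$. The variation $(g_1,0,g_3)$ of the couplings changes $P$ at the rate
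$$2\big[-S^2+S(1+S^2)\cos\theta_1-S^2\cos(\theta_1-\theta_2)\big]=P\,\partial_{\theta_1}q-q\,\partial_{\theta_1}P.$$
The variation $(0,g_2,g_3)$ is symmetric. So at $\vartheta=0$,
$$\partial_\vartheta P=P\,\partial_\varphi q-q\,\partial_\varphi P .$$
The root $\varphi(\kappa)=-\mathrm i\log\zeta(\kappa)$ of $P$ therefore moves with velocity $q$, that is, $\omega(\kappa)=q(\kappa u+\varphi(\kappa)u^\perp)$. Since $\varphi$ is even and $\varphi(0)=\mathrm i\tau_0$,
$$\omega'(0)=2S\sum_{i=1}^2u_i\cosh(\tau_0u_i^\perp)=v(u).\tag{4.7}$$
For diagonal $u$, the last equality uses $2S\cosh\tau_0=1+S^2$.

### 4.3 Contours: proof of Lemma 4.1

The dual edges separating unequal spins form an even subgraph of the dual torus, in the homology class of $mw$ modulo 2, with weight $e^{-2\beta}$ per edge. Split it into *contours*, the boundaries of the triangular-lattice clusters. By (4.3) and (4.4), the total weight of all even subgraphs is at most $Ce^{2m\tau_0}$ times the weight of this class.

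We recall the random-line bounds [PV, Section 6]. Let $Z(\mathcal G)$ be the total weight of the even subgraphs of a dual graph $\mathcal G$. For a line $\Gamma$, let $\Delta(\Gamma)$ be the set of edges inspected in tracing it, and give $\Gamma$ the weight
$$e^{-2\beta|\Gamma|}Z(\mathcal G\setminus\Delta(\Gamma))/Z(\mathcal G).$$
These weights have three properties, whose proofs use only the high-temperature expansion and Griffiths' inequalities.

- They factorize under concatenation, each piece being weighted in the graph left by the earlier ones.
- They decrease as $\mathcal G$ grows.
- Summed over lines from $x$ to their first visit of $y$, they give the two-point function of the dual Ising model on $\mathcal G$.

If $\mathcal G$ does not wrap around the torus, this two-point function is at most $e^{-\tau(y-x)}$, where [MW, PV]
$$\tau(y)=\max\{X\cdot y:\ S(\cosh X_1+\cosh X_2)=1+S^2\}.$$
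The constraint is $P(\mathrm iX)=0$. Hence, for small $\kappa>0$,
$$\tau(y)\ge|y|/C,\qquad\tau(y)\ge(\tau_0-C\kappa^2)|p(y)|+\kappa|u\cdot y|.\tag{4.8}$$

Fix $R\le n/10$. Follow a contour from a marked oriented edge, and cut it each time it reaches distance $R$ from the previous cut. Each piece lies in a box that does not wrap, and the last piece has total weight at most $C$. So the probability that there are $k$ distinct contours, with prescribed marked edges and prescribed increments $y_i$ between cuts, is at most
$$C^{k+1}\exp\Big(2m\tau_0-\sum_i\tau(y_i)\Big).\tag{4.9}$$

Call $x$ *$r$-bad* if $B_x(3r)$ meets a contour whose lift to the plane has diameter at least $r/2$. If $x$ is not $r$-bad, exactly one of $A^\pm_x(r)$ occurs. Neighbouring sites that are not $r$-bad have the same sign in this sense.

For a function $f$ of the spins in $B_0(1)$, with translates $f_x$, let
$$Y_x=\sum_\pm\mathbf 1_{A_x^\pm(r)}\big(f_x-\mu^\pm(f)\big).$$
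Conditioning on the outermost circuit and using (3.1) shows that $Y_x$ has conditional mean $O(e^{-r/C})$ given the spins outside $B_x(2r)$. Thus
$$|\mu(Y_xY_y)|\le Ce^{-r/C}\quad\text{if $x,y$ are at distance more than $4r$ in }\mathbb T.\tag{4.10}$$

*Proof of Lemma 4.1.* Take $R=\lfloor\sqrt n\rfloor$. Some contour $\Gamma$ winds in the direction $w$, and its increments satisfy $\sum|p(y_i)|\ge2m-CR$.

Suppose that $u\cdot x$ varies by more than $n^{7/8}$ along one period of $\Gamma$, or that a second contour has diameter at least $n^{3/4}/2$. By (4.8) with $\kappa=n^{-1/4}$, the one or two contours involved have
$$\sum\tau(y_i)\ge2m\tau_0+n^{5/8}/2.$$
Put $\theta_0=n^{-1/2}\log^2n$, so that $\sum_{|y|=R}e^{-\theta_0\tau(y)}\le\frac12$. By (4.9), the probability of this event is at most
$$C(nm)^2\exp\big(2m\tau_0-(1-\theta_0)(2m\tau_0+n^{5/8}/2)\big)\to0 .$$

So with probability tending to one, all $n^{3/4}$-bad sites lie within distance $Cn^{7/8}$ of the lines $u\cdot x\in a_0+(\pi/\kappa_0)\mathbb Z$, for some $a_0$. The sign is constant between these bands, and it alternates by antiperiodicity. Choose $a_0$ so that it is the sign of $\sin(\kappa_0(u\cdot x-a_0))$.

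By (4.10) with $f=\sigma_0$ and $r=n^{3/4}$, we have $\sum\chi_xY_x=o(nm)$ in $L^2$. Hence, in probability,
$$F=m^*\sum_x\chi_x\operatorname{sgn}\sin(\kappa_0(u\cdot x-a_0))+o(nm)=\frac{4m^*nm}{\mathrm i\pi}e^{-\mathrm i\kappa_0a_0}+o(nm).$$
So $a=a_0+o(n)$, and the lemma follows. ∎

We need one more consequence of (4.9). Let $F_l,G_l$ be the contributions of ring $l$ to $F,G$. Then
$$\mu(|G_0|^2)\le Cn\log^2n.\tag{4.11}$$

To see this, take $r=\log^2n$ and $R=\lfloor r/8\rfloor$. Every contour of diameter at least $r/2$ has at least one increment. By (4.9), these contours have more than $M$ increments in total with probability at most $Ce^{2m\tau_0-Mr/C}$. The expected total is thus at most $Cm/r$, and each increment accounts for at most $Cr^2$ bad sites. By translation invariance, the number of $r$-bad sites in ring $0$ has mean at most $Cr$. Its second moment is therefore at most $Cnr$.

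For $f=\sigma_0j_0$ we have $\mu^\pm(f)=0$, by the symmetry $x\to-x$. So $G_0$ equals $-\sum\chi_xY_x$ up to the contribution of bad sites, and (4.10) gives (4.11).

### 4.4 A commutator: proof of Lemma 4.2

Let $R_l=G_l-\mathrm i\kappa_0v(u)F_l$. By (4.1),
$$G_0+F_0(J_0-J_{-1})=\sum_{x\ne y\text{ in ring }0}\chi_x\sigma_xj_y .$$
By (4.2), the right side vanishes when summed over ring $0$ against the Boltzmann weight. So the transfer matrix from ring $-2$ to ring $2$, with $R_0$ inserted, is
$$\mathsf R=\mathsf JF_0\mathsf T-\mathsf TF_0\mathsf J-\mathrm i\kappa_0v(u)\,\mathsf TF_0\mathsf T .$$
Since $|R_0|\le Cn$, its entries are dominated by those of $Cn\mathsf T^2$. Thus $\|\mathsf R\|\le Cn\|\mathsf T\|^2$.

Multiplication by $F_0$ has norm at most $n$, and it multiplies the eigenvalue of $\Theta$ by $e^{\mathrm i\kappa_0\|u\|^2}$. By (4.5), the only nonzero matrix elements of $\Pi\mathsf R\Pi$ are therefore
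$$t_{\kappa+\kappa_0}t_\kappa\big[\mathrm i\omega(\kappa+\kappa_0)-\mathrm i\omega(\kappa)-\mathrm i\kappa_0v(u)+O(e^{-n/C})\big]\langle\psi_{\kappa+\kappa_0},F_0\psi_\kappa\rangle .$$
By (4.7) the bracket is $O(\epsilon/n)$. Hence $\|\Pi\mathsf R\Pi\|\le C\epsilon\|\mathsf T\|^2$ for large $n$, with $C$ independent of $\epsilon$. The same holds for the entrywise conjugate $\bar{\mathsf R}$, because $\Pi$ is real.

For $\log^2n\le l\le m-\log^2n$,
$$\mu(R_0\bar R_{2l})=\frac{\mathrm{Tr}(\mathsf R\,\mathsf T^{l-2}\,\bar{\mathsf R}\,\mathsf T^{m-l-2})}{\mathrm{Tr}\,\mathsf T^m}.$$
By (4.6), we may insert $\Pi$ next to both powers of $\mathsf T$ in the numerator, at a cost $O(n^{-8})$. Hölder's inequality for traces and $t_\kappa\ge\|\mathsf T\|/C$ then give $|\mu(R_0\bar R_{2l})|\le C\epsilon^2$ for large $n$.

For the remaining $O(\log^2n)$ values of $l$, we use (4.11) and $|\kappa_0F_0|\le\pi$. Altogether,
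$$\Big\|\sum_lR_{2l}\Big\|_2^2\le Cmn\log^4n+C\epsilon^2m^2 .$$
The sum over odd rings is a translate of this one, up to a phase. Since $n\log^4n=o(m)$ and $\epsilon$ is arbitrary, the lemma follows. ∎

### 4.5 Proof of Theorem 2.5

Write $v=v(u)$. We may assume $\epsilon\le1$ and $K\ge|v|+1$. Put
$$W_i=B_0((K+iV)t),\qquad n=\lceil10(K+3V)t\rceil,\qquad t_1=\sqrt n .$$
Let $\sigma_s=\Phi_{0,s}(\xi^u)$. Let $\eta_s$ be the stationary process on the twisted torus, with $\eta_0\sim\mu$ independent of everything else. Drive it by the same arrivals as $\sigma_s$, in a fundamental domain containing $W_3$.

*Motion of the interface.* We use the forward–backward decomposition of Lyons and Zheng [LZ]. Subtracting the martingale decompositions of $F$ for the process and for its time reversal gives
$$F(\eta_s)-F(\eta_0)=\tfrac12(M_s-M_s^*)+\int_0^sG(\eta_{s'})\,ds',$$
with $\|M_s\|_2,\|M^*_s\|_2\le C\sqrt{nms}$. By Lemma 4.2 and Gronwall's inequality,
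$$\|F(\eta_s)-e^{\mathrm i\kappa_0vs}F(\eta_0)\|_2=o(nm)\quad\text{uniformly in }s\le n.$$
Together with Lemma 4.1, this gives, in probability,
$$a(\eta_{t-t_1})=a(\eta_0)-vt+o(t).\tag{4.12}$$

Translation by $u$ preserves $\mu$ and shifts $a$ by $\|u\|^2$. So the event
$$\mathcal A=\{a(\eta_0)\in[\epsilon t/3,2\epsilon t/3]\}$$
has probability bounded below as $t\to\infty$. It is independent of the process $\sigma$. It therefore suffices to prove the conclusion on $\mathcal A$, outside an event of probability $o(1)$.

*From circuits to agreement.* Given the outermost plus circuit in $A^+_x(n^{3/4})$, the spins in $B_x(n^{3/4})$ dominate $\mu^+$. Also $Vt_1<n^{3/4}$. So for fixed $s$ and $x\in W_1$,
$$\mathbb P\big(\eta_s\in A_x^\pm(n^{3/4}),\ \eta_{s+t_1}(x)\ne\Phi_{s,s+t_1}(\pm)_x\big)\le e(t_1)+Ce^{-t_1}.$$
The same bound holds for $\mathbb P(\sigma_{t_1}(x)\ne\Phi_{0,t_1}(+)_x)$ when $u\cdot x>\epsilon t/6$.

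By Lemma 2.4, we may discard all these events for $x\in W_1$ and $s\in\{0,t-t_1\}$. We also discard the failure of Lemma 4.1 at these two times, the failure of (4.12), and light rays from $W_1$ that travel farther than $Vt$.

*Comparison.* Work on $\mathcal A$, and let $x\in W_1$.

- If $u\cdot x\le\epsilon t/6$, then $\eta_0\in A_x^-(n^{3/4})$ by Lemma 4.1. So $\eta_{t_1}(x)=\Phi_{0,t_1}(-)_x\le\sigma_{t_1}(x)$.
- If $u\cdot x>\epsilon t/6$, then $\sigma_{t_1}(x)=\Phi_{0,t_1}(+)_x\ge\eta_{t_1}(x)$.

Thus $\eta_{t_1}\le\sigma_{t_1}$ on $W_1$. By monotonicity, $\eta_t\le\sigma_t$ on $W_0$.

Finally, let $x\in W_0$ with $u\cdot x\ge(\epsilon-v)t$. By (4.12) and Lemma 4.1, $\eta_{t-t_1}\in A_x^+(n^{3/4})$. Hence
$$\sigma_t(x)\ge\eta_t(x)=\Phi_{t-t_1,t}(+)_x\ge\Phi_{0,t}(+)_x\ge\sigma_t(x).$$
This proves Theorem 2.5, and with it Theorems 2.2 and 1.1. ∎

## References

- [A] M. Aizenman, Translation invariance and instability of phase coexistence in the two-dimensional Ising system, *Comm. Math. Phys.* 73 (1980).
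- [BG] C. H. Bennett, G. Grinstein, Role of irreversibility in stabilizing complex and nonergodic behavior in locally interacting discrete systems, *Phys. Rev. Lett.* 55 (1985).
- [BrG] M. Bramson, L. Gray, A useful renormalization argument, in *Random Walks, Brownian Motion, and Interacting Particle Systems* (1991).
- [CCS] J. T. Chayes, L. Chayes, R. H. Schonmann, Exponential decay of connectivities in the two-dimensional Ising model, *J. Stat. Phys.* 49 (1987).
- [CD] D. Cimasoni, H. Duminil-Copin, The critical temperature for the Ising model on planar doubly periodic graphs, arXiv:1209.0951.
- [Ci] D. Cimasoni, A generalized Kac–Ward formula, arXiv:1004.3158.
- [CL] S. Chakraborty, J. Y. Lee, Renormalization for robust memory without synchronization, arXiv:2610.40651.
- [CR] N. Crawford, W. De Roeck, Stability of the uniqueness regime for ferromagnetic Glauber dynamics under non-reversible perturbations, arXiv:1612.02620.
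- [GB] C. Godrèche, A. J. Bray, Nonequilibrium stationary states and phase transitions in directed Ising models, arXiv:0911.4011.
- [GG] S. Ganguly, R. Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions, arXiv:2611.31180.
- [GL] C. Godrèche, J.-M. Luck, Generic phase coexistence in the totally asymmetric kinetic Ising model, arXiv:1704.06120.
- [GP] C. Godrèche, M. Pleimling, Dynamics of the two-dimensional directed Ising model: zero-temperature coarsening, arXiv:1505.06587.
- [Gr] L. Gray, Toom's stability theorem in continuous time, in *Perplexing Problems in Probability* (1999).
- [GS] R. Gheissari, A. Sly, Rapid phase ordering of Ising dynamics on $\mathbb Z^2$, arXiv:2605.08052.
- [HT] I. Hartarsky, F. Toninelli, Kinetically constrained models out of equilibrium, arXiv:2212.08437.
- [K] H. Künsch, Non reversible stationary measures for infinite interacting particle systems, *Z. Wahrsch. Verw. Gebiete* 66 (1984).
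- [Li] T. M. Liggett, *Interacting Particle Systems*, Springer (1985).
- [LMST] E. Lubetzky, F. Martinelli, A. Sly, F. Toninelli, Quasi-polynomial mixing of the 2D stochastic Ising model with "plus" boundary up to criticality, *J. Eur. Math. Soc.* 15 (2013).
- [LSS] T. M. Liggett, R. H. Schonmann, A. M. Stacey, Domination by product measures, *Ann. Probab.* 25 (1997).
- [LZ] T. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, *Astérisque* 157–158 (1988).
- [MW] B. M. McCoy, T. T. Wu, *The Two-Dimensional Ising Model*, Harvard University Press (1973).
- [PV] C.-E. Pfister, Y. Velenik, Interface, surface tension and reentrant pinning transition in the 2D Ising model, *Comm. Math. Phys.* 204 (1999).
- [T] A. L. Toom, Stable and attractive trajectories in multicomponent systems, in *Multicomponent Random Systems* (1980).
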